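\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage[left=3.2cm, right=3.2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{UP}{Uniqueness problem for McDuff decompositions}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rB}{\operatorname{B}}
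\newcommand{\rH}{\operatorname{H}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nonunique McDuff decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuum of non-McDuff type ${\rm II_1}$ factors, no two of which are stably isomorphic, that all become isomorphic after tensoring with the hyperfinite factor $R$. This gives a negative solution to the uniqueness problem for McDuff decompositions. We also determine what the tensor product with $R$ retains: $M \ovt R \cong N \ovt R$ if and only if there is an $M$-$N$-correspondence that is invertible up to weak equivalence, with its conjugate as inverse.
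\end{abstract}

\keywords{McDuff factors; Property Gamma; Twisted crossed products; Gaussian actions; Correspondences}

\maketitle

\section{Introduction and statement of the main results}

Throughout, von Neumann algebras have separable predual and Hilbert spaces are separable. We write $R$ for the hyperfinite type ${\rm II_1}$ factor and $R_\infty$ for the amenable factor of type ${\rm III_1}$. Two factors are {\bf stably isomorphic} if their tensor products with $\rB(\ell^2)$ are isomorphic.

A factor $\mathcal M$ is {\bf McDuff} if $\mathcal M \cong \mathcal M \ovt R$. In type ${\rm II_1}$, this happens exactly when the central sequence algebra is noncommutative \cite{Mc70}. Following \cite{HMV16}, a {\bf McDuff decomposition} of $\mathcal M$ is a decomposition $\mathcal M = M \ovt P$ in which $M$ is not McDuff and $P$ is an amenable factor not of type ${\rm I}$. The basic question is whether $\mathcal M$ determines $M$, that is, whether the amenable factor can be cancelled.

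\begin{UP}
Let $M$ and $N$ be non-McDuff type ${\rm II_1}$ factors such that $M \ovt R \cong N \ovt R$. Are $M$ and $N$ stably isomorphic?
\end{UP}

Popa gave a positive answer for full factors \cite{Po07}. Houdayer--Marrakchi--Verraedt extended his theorem to arbitrary types, and showed that fullness of $M$ is equivalent to uniqueness of the decomposition up to stable {\em unitary} conjugacy \cite[Theorem E]{HMV16}. For factors with property Gamma, only uniqueness up to isomorphism can therefore be expected. Ioana--Spaas \cite{IS19} proved it for the factors $M = \rL^\infty(X) \rtimes \Gamma$ of free ergodic probability measure preserving (pmp) actions in two cases: when $\Gamma = \F_n$ is a free group, and when $\Gamma$ is not inner amenable and the orbit equivalence relation has a property introduced by Jones--Schmidt. To our knowledge, no instance of nonuniqueness was known.

Our starting point is the paper \cite{HI22}. There, Houdayer--Isono prove the Haagerup--St\o rmer conjecture for almost periodic factors absorbing $R_\infty$, and they use uniqueness of McDuff decompositions to tell such factors apart. The conjecture has since been proved in general \cite{Is23, HM26}. We deal here with the isomorphism question. The first main result is that cancellation fails.

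\begin{letterthm}\label{thmA}
There is a family $(M_S)_S$ of type ${\rm II_1}$ factors, indexed by all sets $S$ of prime numbers, with the following properties.
\begin{enumerate}[\rm (i)]
\item No $M_S$ is McDuff.
\item $M_S \ovt R \cong M_{S'} \ovt R$ for all $S, S'$.
\item $M_S$ and $M_{S'}$ are stably isomorphic only if $S = S'$.
\end{enumerate}
The factor $M_\emptyset$ is the crossed product of a free ergodic pmp action of $\F_\infty \times \F_\infty$, and every $M_S$ is a twisted crossed product of the same action.
\end{letterthm}

Since $R_\infty \cong R \ovt R_\infty$, the almost periodic type ${\rm III_1}$ factor $M_\emptyset \ovt R_\infty$, which belongs to the class of \cite[Theorem A]{HI22}, also has a continuum of inequivalent McDuff decompositions. The theorem of Ioana--Spaas for free groups already fails for $\F_2 \times \F_2$ (see Remark \ref{rem-two}).

The second main result identifies the information about $M$ that $M \ovt R$ does contain. We write $\sim$ for weak equivalence of correspondences.

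\begin{letterthm}\label{thmB}
For all type ${\rm II_1}$ factors $M$ and $N$, the following are equivalent:
\begin{enumerate}[\rm (i)]
\item $M \ovt R \cong N \ovt R$.
\item There is an $M$-$N$-correspondence $\cH$ such that
$$\cH \otimes_N \overline{\cH} \sim \rL^2(M) \quad \text{and} \quad \overline{\cH} \otimes_M \cH \sim \rL^2(N).$$
\end{enumerate}
\end{letterthm}

With isomorphisms in place of weak equivalences, condition (ii) is Morita equivalence, that is, stable isomorphism. By Theorem \ref{thmA}, the two notions differ even among non-McDuff factors.

The proof of Theorem \ref{thmA} rests on a $2$-cocycle $\omega$ built from an infinite chain of Gaussian matrices, taken modulo a product of special unitary groups of rapidly growing size. The chain carries a sequence of projective cocycles whose multipliers are alternately $\omega$ and $\overline\omega$. The tensor product of two consecutive ones is close to a coboundary, with summable errors. An Eilenberg swindle then shows that tensoring with $R$ removes $\omega$ (Theorem \ref{thm-swindle}). This mechanism is modeled on the pumping of a Dixmier--Douady class along a family of spin chains \cite{KS20, OR24}.

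The main point is that $\omega$ is not a coboundary (Theorem \ref{thm-nontrivial}). If it were, an adaptation of Popa's spectral gap argument for cocycles \cite{Po08} would give equivariant fields of rank one projections that are stable under Gaussian noise. A trilinear estimate along the chain rules this out (Proposition \ref{prop-noise}). The rigidity theorems of Popa--Vaes \cite{PV14} and Monod--Shalom \cite{MS06} then distinguish the factors.

The proof of Theorem \ref{thmB} is independent. It is an Elliott type intertwining of completely positive maps, and it adapts tools from the proofs of the uniqueness of the injective type ${\rm II_1}$ factor by Connes \cite{Co76} and Haagerup \cite{Ha85}.

{\hypersetup{linkcolor=black} \tableofcontents}

\section{Preliminaries}

\subsection{Twisted crossed products}

Let $\Gamma \acts X$ be a pmp action of a countable group. A {\bf $2$-cocycle} is a measurable map $\omega : \Gamma \times \Gamma \times X \to \T$ such that $\omega(e,e,\cdot) = 1$ and
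$$\omega(g,h,kx)\, \omega(gh,k,x) = \omega(g,hk,x)\, \omega(h,k,x).$$
An {\bf $\omega$-cocycle} with values in a tracial von Neumann algebra $Q$ is a measurable map $v : \Gamma \times X \to \cU(Q)$ such that
$$v(g,hx)\, v(h,x) = \omega(g,h,x)\, v(gh,x).$$
When $\omega = 1$, we call $v$ a cocycle. The $2$-cocycle $\omega$ is a {\bf coboundary} if there is an $\omega$-cocycle with values in $\C$. The group of $2$-cocycles modulo coboundaries is denoted by $\rH^2(\Gamma \acts X)$.

Put $A = \rL^\infty(X)$. The twisted crossed product $A \rtimes_\omega \Gamma$ is the tracial von Neumann algebra generated by $A$ and unitaries $(u_g)_{g \in \Gamma}$ with
$$u_g^* a u_g = a(g\, \cdot), \qquad u_g u_h = u_{gh}\, \omega(g,h,\cdot), \qquad \tau(u_g a) = \delta_{g,e} \int_X a.$$
For a free ergodic action of an infinite group, this is a type ${\rm II_1}$ factor with Cartan subalgebra $A$. The inclusion of $A$ determines the orbit equivalence relation together with the class of $\omega$ \cite{FM77}.

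The next proposition collects consequences of known theorems.

\begin{prop}\label{prop-rigidity}
Let $\Gamma = \Gamma_1 \times \Gamma_2$ be a product of two countable nonabelian free groups. Let $\Gamma \acts X$ be a free pmp action for which $\Gamma_1$ and $\Gamma_2$ are both ergodic, and let $\omega, \omega'$ be $2$-cocycles.
\begin{enumerate}[\rm (i)]
\item The factor $A \rtimes_\omega \Gamma$ is not McDuff.
\item If $A \rtimes_\omega \Gamma$ and $A \rtimes_{\omega'} \Gamma$ are stably isomorphic, then there are $\delta \in \Aut(\Gamma)$ and a pmp automorphism $\Delta$ of $X$ with $\Delta(gx) = \delta(g)\Delta(x)$, such that $(\delta,\Delta)$ carries the class of $\omega$ to the class of $\omega'$.
\end{enumerate}
\end{prop}

\begin{proof}
$(\rm i)$ This is Choda's argument \cite{Ch82}. If $x_n = \sum_g u_g a_{n,g}$ is a bounded central sequence, then the vectors $(\|a_{n,g}\|_2)_g \in \ell^2(\Gamma)$ are asymptotically invariant under conjugation. The group $\Gamma$ is not inner amenable, so $\|x_n - a_{n,e}\|_2 \to 0$. Hence any two central sequences asymptotically commute.

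$(\rm ii)$ Let $C$ be a Cartan subalgebra of $M = A \rtimes_\omega \Gamma$, and put $B_i = A \rtimes_\omega \Gamma_i$. Since $\Gamma_2$ is free, $M$ is the crossed product of $B_1$ by a genuine trace preserving action of $\Gamma_2$. By \cite[Theorem 1.6]{PV14}, an amenable subalgebra of such a crossed product either intertwines into $B_1$ in the sense of Popa, or has a normalizer that is amenable relative to $B_1$. As $\Gamma_2$ is nonamenable, $C \preceq_M B_1$. Likewise, $C \preceq_M B_2$. The algebras $C, B_1, B_2$ are regular in the factor $M$, and $B_1, B_2$ form a commuting square over $A$. Therefore $C \preceq_M A$ by \cite[Lemmas 2.4 and 2.8]{DHI19}, and $C$ is unitarily conjugate to $A$ by \cite[Theorem A.1]{Po06}.

A stable isomorphism thus induces a stable orbit equivalence of $\Gamma \acts X$ with itself that carries the class of $\omega$ to that of $\omega'$. Monod--Shalom \cite[Theorem 1.6 and Section 2]{MS06} proved that, for actions as in the statement, such a stable orbit equivalence has compression constant $1$ and coincides, up to an element of the full group, with a conjugacy $(\delta,\Delta)$. The full group acts trivially on cohomology, so (ii) follows.
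\end{proof}

\subsection{Gaussian spaces}

We refer to \cite{Ja97}. Let $Y$ be the Gaussian probability space of a real Hilbert space with complexification $H$. The Wiener chaos decomposition is $\rL^2(Y) = \bigoplus_{i \geq 0} I_i(H^{\odot i})$, where $I_i$ is normalized to be an isometry on the symmetric tensors in $H^{\otimes i}$. The {\bf number operator} $\cN$ equals $i$ on the $i$th summand. If $y,y'$ are independent and $0 \leq \rho \leq 1$, then the conditional expectation of $f(\rho y + \sqrt{1-\rho^2}\, y')$ given $y$ is $(\rho^{\cN}f)(y)$. All this applies to Hilbert space valued functions. On each chaos, the $\rL^q$-norms with $2 \leq q < \infty$ are equivalent. The Gaussian action of a mixing orthogonal representation is mixing.

We need Wick's formula for a product of three functions. Indices $j$ are taken modulo $3$. Let $\cH_1,\cH_2,\cH_3$ be Hilbert spaces and $a_j \in \HS(\cH_{j+1},\cH_j) \otimes H^{\odot i_j}$, where $\HS$ denotes the Hilbert--Schmidt class. Suppose that $i_j = m_j + m_{j+1}$ for integers $m_j \geq 0$, which are then unique. The canonical bilinear form on $H$ turns $a_j$ into an operator
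$$\widetilde a_j : \cH_{j+1} \otimes H^{\otimes m_{j+1}} \to \cH_j \otimes H^{\otimes m_j}$$
with $\|\widetilde a_j\|_{\HS} = \|a_j\|$. Then
\begin{equation}\label{eq-wick}
\int_Y \Tr\big(I_{i_1}(a_1)\, I_{i_2}(a_2)\, I_{i_3}(a_3)\big) = \frac{\sqrt{i_1!\, i_2!\, i_3!}}{m_1!\, m_2!\, m_3!}\, \Tr(\widetilde a_1 \widetilde a_2 \widetilde a_3).
\end{equation}
If there are no such $m_j$, the integral vanishes. Indeed, both sides are bounded trilinear forms, and on elementary tensors this is the scalar formula. We denote by $C_D \geq 1$ the sum of the numerical coefficients in \eqref{eq-wick} over the finitely many admissible triples with $i_1,i_2 \leq D$. It depends only on $D$.

\subsection{Spectral gap}

Let $|\cdot|$ be the word length on $\F_2$. A unitary representation $\pi$ of $\F_2$ has {\bf decay} $t > 0$ if $\langle \pi(g)\xi,\eta\rangle = O(e^{-t|g|})$ for all $\xi,\eta$ in some total set of vectors. This property passes to direct sums and to tensor products with arbitrary representations. Decay rates add under tensor products.

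\begin{lem}\label{lem-gap}
For every $t > 0$ there is $L(t) > 0$ such that, whenever $\pi$ has decay $t$,
$$\|\xi\| \leq L(t) \max_s \|\pi(s)\xi - \xi\| \quad \text{for every vector } \xi,$$
where $s$ runs over the two free generators.
\end{lem}

\begin{proof}
Otherwise, a direct sum of counterexamples has decay $t$ and almost invariant vectors. A high tensor power of it still has almost invariant vectors, and has square summable coefficients on a total set. It is then weakly contained in the regular representation, which contradicts the nonamenability of $\F_2$.
\end{proof}

\section{\texorpdfstring{$R$-trivial $2$-cocycles}{R-trivial 2-cocycles}}

\subsection{Removing a \texorpdfstring{$2$}{2}-cocycle by tensoring with \texorpdfstring{$R$}{R}}

\begin{df}
A $2$-cocycle $\omega$ for $\Gamma \acts X$ is {\bf $R$-trivial} if there are a measurable map $\theta : X \to \Aut(R)$ and an $\omega$-cocycle $v$ with values in $R$ such that
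$$\Ad(v(g,x)) = \theta_{gx} \circ \theta_x^{-1}$$
for every $g \in \Gamma$ and almost every $x \in X$.
\end{df}

\begin{lem}\label{lem-untwist}
If the action is free and ergodic and $\omega$ is $R$-trivial, then
$$(A \rtimes_\omega \Gamma) \ovt R \cong (A \rtimes \Gamma) \ovt R.$$
\end{lem}

\begin{proof}
In $(A \rtimes \Gamma) \ovt R$, put $w_g = u_g\, v(g,\cdot)$, where $v(g,\cdot) \in A \ovt R$. Then $A$ and the $w_g$ satisfy the relations and the trace condition defining $A \rtimes_\omega \Gamma$, so they generate a copy $N$ of it. The functions $x \mapsto \theta_x(b)$, for $b \in R$, form a copy $Q \subset A \ovt R$ of $R$. It commutes with $A$. It also commutes with $w_g$, because $v(g,x)^*\theta_{gx}(b)v(g,x) = \theta_x(b)$. As $A$ and $Q$ generate $A \ovt R$, the commuting subfactors $N$ and $Q$ generate $(A \rtimes \Gamma) \ovt R$. This factor is finite, so it is isomorphic to $N \ovt Q$.
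\end{proof}

\subsection{A chain of Gaussian matrices}\label{ss-chain}

Fix a prime number $p$ and put $t_n = 64^{-n}$. Starting from $\eps_1 = 1/2$, choose recursively integers $D_n$ and numbers $\eps_{n+1}$ such that
\begin{equation}\label{eq-eps}
2e^{-t_{n+1}D_n} \leq \frac{\eps_n}{3} \quad \text{and} \quad \eps_{n+1} = \frac{\eps_n}{3C_{D_n}}.
\end{equation}
Put $r_0 = p$. For $n \geq 1$, choose a multiple $r_n$ of $p$ so large that:
\begin{itemize}
\item $r_n^{-1/2} \leq \eps_{n+1}$.
\item For every $d \geq r_n$, a $d \times d$ matrix with independent centered complex Gaussian entries of variance $1/d$ has, on average, at most $4^{-n}d$ singular values in $[0,4^{-n}]$.
\end{itemize}
The second condition holds for large $r_n$ by the quarter circle law, whose density is bounded by $2/\pi < 1$.

Let $\Lambda = \F_2 \times \F_2$, with length $|(g_1,g_2)| = |g_1|+|g_2|$. The function $e^{-t|g|}$ is positive definite for every $t > 0$ \cite{Ha79}. For $n \geq 1$, let $W_n = \C^{r_{n-1}} \otimes \overline{\C^{r_n}}$ be the space of $r_{n-1} \times r_n$ matrices, and let $d_n = r_{n-1}r_n$ be its dimension. Let $Y_n$ be the space of families
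$$y_n = (y_{n,i}(g))_{i \geq 1,\, g \in \Lambda}, \qquad y_{n,i}(g) \in W_n,$$
with the following measure. For each $i$ and each matrix entry, we take a centered circular complex Gaussian process on $\Lambda$ with covariance $e^{-t_n|g^{-1}h|}$, and these processes are independent. The group $\Lambda$ acts on $Y_n$ by left translation. This is a Gaussian action, and both free factors of $\Lambda$ act with decay $t_n$ on its first chaos.

Put $K_n = \SU(r_n)$ and $K = \prod_{n \geq 0} K_n$. The compact group $K$ acts on $Y = \prod_{n \geq 1} Y_n$ by
$$(k y)_{n,i}(g) = k_{n-1}\, y_{n,i}(g)\, k_n^{-1}.$$
This action preserves the measure and commutes with $\Lambda$. Let $Z_n \subset K_n$ be the group of scalar $p$th roots of unity, and let $Z = \{(\zeta 1)_n : \zeta^p = 1\} \subset K$. We identify $Z$ with a subgroup of $\T$. It acts trivially on $Y$. Almost surely, $y_{n,1}(e),\dots,y_{n,d_n}(e)$ form a basis of $W_n$. Hence $K/Z$ acts essentially freely on $Y$, and $(K_0 \times K_1)/Z$ acts essentially freely on $Y_1$.

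Let $X = Y/K$, with the induced action of $\Lambda$. Fix a Borel section $s : X \to Y$ and a Borel map $\kappa = (\kappa_n)_n : \Lambda \times X \to K$ such that $\kappa(e,\cdot) = 1$ and
$$s(gx) = \kappa(g,x)\, g\, s(x).$$
By freeness, there is a $2$-cocycle $\omega$ with values in $Z$ such that
\begin{equation}\label{eq-omega}
\kappa(g,hx)\, \kappa(h,x) = \omega(g,h,x)\, \kappa(gh,x).
\end{equation}
Each $\kappa_n$ is thus an $\omega$-cocycle with values in $\M_{r_n}(\C)$.

\begin{lem}\label{lem-link}
There are measurable fields of unitaries $V_n(x) : \C^{d_n} \to W_n$ such that the cocycles
$$b_n(g,x) = V_n(gx)^* \big(\kappa_{n-1}(g,x) \otimes \overline{\kappa_n(g,x)}\big) V_n(x)$$
satisfy $\sum_n \|b_n(g,x) - 1\|_2 < \infty$ for every $g \in \Lambda$ and almost every $x$. Here $\|\cdot\|_2$ refers to the normalized trace.
\end{lem}

\begin{proof}
Let $G_n(y) : \C^{d_n} \to W_n$ be the matrix with columns $d_n^{-1/2}y_{n,i}(e)$, for $1 \leq i \leq d_n$, and let $U_n(y)$ be its polar part. It is almost surely unitary, and $U_n(ky) = (k_{n-1} \otimes \overline{k_n})U_n(y)$. Put $V_n = U_n \circ s$. Then $b_n(g,x) = U_n(gy)^*U_n(y)$ for every $y$ in the orbit $x$.

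Put $\delta = 4^{-n}$ and $\phi(G) = G\max(|G|,\delta)^{-1}$. The map $\phi$ is $\delta^{-1}$-Lipschitz for $\|\cdot\|_2$, since it is a corner of the functional calculus of $\left(\begin{smallmatrix} 0 & G \\ G^* & 0\end{smallmatrix}\right)$ by a $\delta^{-1}$-Lipschitz function. By the choice of $r_n$ and of the covariance,
$$\int_Y \|U_n(y) - \phi(G_n(y))\|_2^2\, dy \leq \delta \quad \text{and} \quad \int_Y \|G_n(gy) - G_n(y)\|_2^2\, dy \leq 2t_n|g|.$$
Consequently,
$$\Big(\int_X \|b_n(g,x)-1\|_2^2\, dx\Big)^{1/2} \leq 2\delta^{1/2} + \delta^{-1}(2t_n|g|)^{1/2} = 2^{-n}\big(2+\sqrt{2|g|}\big),$$
and this is summable in $n$.
\end{proof}

\begin{thm}\label{thm-swindle}
The $2$-cocycle $\omega$ is $R$-trivial.
\end{thm}

\begin{proof}
For even $n$, equip $E_n = \C^{r_n}$ with $\kappa_n$. For odd $n$, equip $E_n = \overline{\C^{r_n}}$ with $\overline{\kappa_n}$. Let $Q = \bigotimes_{n \geq 0}\rB(E_n)$ be the tracial infinite tensor product, and let $\beta(g,x) \in \Aut(Q)$ be the product of the corresponding inner automorphisms. The space $E_{n-1} \otimes E_n$ is $W_n$ for odd $n$ and $\overline{W_n}$ for even $n$. For even $n$, we replace $V_n$ and $b_n$ by their complex conjugates.

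Grouping the indices as $(0,1),(2,3),\dots$ gives isomorphisms
$$\theta'_x = \bigotimes_{n \text{ odd}} \Ad(V_n(x)^*) : Q \to Q' = \bigotimes_{n \text{ odd}} \M_{d_n}(\C).$$
Grouping them as $0,(1,2),(3,4),\dots$ gives isomorphisms
$$\theta''_x = \id \otimes \bigotimes_{n \geq 2 \text{ even}} \Ad(V_n(x)^*) : Q \to Q'' = \M_p(\C) \otimes \bigotimes_{n \geq 2 \text{ even}} \M_{d_n}(\C).$$
By Lemma \ref{lem-link}, the products
$$v' = \bigotimes_{n \text{ odd}} b_n \quad \text{and} \quad v'' = \kappa_0 \otimes \bigotimes_{n \geq 2 \text{ even}} b_n$$
converge almost everywhere in $\|\cdot\|_2$. The first is a cocycle and the second is an $\omega$-cocycle. Moreover,
$$\theta'_{gx} \circ \beta(g,x) \circ (\theta'_x)^{-1} = \Ad(v'(g,x)), \qquad \theta''_{gx} \circ \beta(g,x) \circ (\theta''_x)^{-1} = \Ad(v''(g,x)).$$

Put $\theta_x = \theta''_x \circ (\theta'_x)^{-1}$ and $v(g,x) = v''(g,x)\, \theta_x(v'(g,x)^*)$. Then $\Ad(v(g,x)) = \theta_{gx} \circ \theta_x^{-1}$. Using this identity for $h$, we get
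\begin{align*}
v(g,hx)\, v(h,x) &= v''(g,hx)\, v(h,x)\, \theta_x(v'(g,hx)^*) \\
&= v''(g,hx)\, v''(h,x)\, \theta_x(v'(gh,x)^*) = \omega(g,h,x)\, v(gh,x).
\end{align*}
It remains to identify $Q'$ and $Q''$ with $R$.
\end{proof}

\section{Noise stable fields of projections}

We keep the notation of Subsection \ref{ss-chain}. Let $\Lambda \acts Y_0$ be the Gaussian action of a multiple of the regular representation, with $K$ acting trivially. This Bernoulli shift will be used to make our actions free. The goal of this section is the following result.

\begin{thm}\label{thm-nontrivial}
The $2$-cocycle $\omega$ is not a coboundary for the action $\Lambda \acts Y_0 \times X$.
\end{thm}

In this section, we write $Y$ for $\prod_{n \geq 0}Y_n$ and $X$ for its quotient by $K$. We extend $s$ by the identity of $Y_0$, which does not affect $\kappa$ and $\omega$. For $n \geq 1$, we split $Y = Y_{\leq n} \times Y_{>n}$. Let $\cN_m$ be the number operator of $Y_m$, and put
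$$T_n = \exp\Big(-\sum_{m>n} t_m \cN_m\Big).$$
This is a Markov operator on $Y_{>n}$ that commutes with $\Lambda \times K$. We have $(T_nf)(z) = \mathbb E(f(z') \mid z)$, where $z'_m = e^{-t_m}z_m + \sqrt{1-e^{-2t_m}}\, z''_m$ and $z''$ is an independent copy of $z$. We denote by $\Omega_n$ the probability space of the pairs $(z,z')$.

\subsection{A trilinear estimate}

A unitary representation of $K_n$ is {\bf charged} if $Z_n$ has no nonzero fixed vector in it. Every nontrivial irreducible representation of $\SU(r_n)$ has dimension at least $r_n$. So if $a$ is a Hilbert--Schmidt intertwiner with values in a charged representation, its nonzero singular values have multiplicity at least $r_n$, and
\begin{equation}\label{eq-flat}
\|a\| \leq r_n^{-1/2}\|a\|_{\HS}.
\end{equation}
Given representations $\cH,\cH'$ of $K_n$, a measurable map $f : Y_{>n} \to \HS(\cH',\cH)$ is {\bf equivariant} if $f(kz) = k_n f(z) k_n^{-1}$ for every $k \in K$ and almost every $z$. In particular, $f$ is invariant under $K_m$ for all $m > n$.

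\begin{prop}\label{prop-noise}
Let $n \geq 1$, and let $\cH_1,\cH_2,\cH_3$ be unitary representations of $K_n$ with $\cH_1$ charged. Let $f_j : Y_{>n} \to \HS(\cH_{j+1},\cH_j)$ be equivariant maps with $\|f_j(z)\|_{\HS} \leq 1$ almost everywhere. Then
$$\Big|\int_{Y_{>n}} \Tr\big((T_nf_1)(T_nf_2)(T_nf_3)\big)\Big| \leq \eps_n.$$
\end{prop}

\begin{proof}
Taking conditional expectations onto $Y_{n+1} \times \dots \times Y_N$ preserves the hypotheses, and the integrals converge as $N \to \infty$. So we may fix $N$, assume that the maps depend only on the coordinates of index at most $N$, and argue by downward induction on $n$. If $n = N$, the $f_j$ are constant intertwiners. By \eqref{eq-flat}, the integral is then at most $r_n^{-1/2} \leq \eps_n$ in modulus.

Assume that $n < N$. Write a point of $Y_{>n}$ as $(y,z)$ with $y \in Y_{n+1}$ and $z \in Y_{>n+1}$. Put $t = t_{n+1}$ and $D = D_n$, and let $H$ be the first chaos of $Y_{n+1}$. Expand
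$$f_j(\cdot,z) = \sum_{i \geq 0} I_i(f_{j,i}(z)), \qquad \sum_{i \geq 0}\|f_{j,i}(z)\|^2 \leq 1.$$
For fixed $z$, the function
$$F_j = (T_nf_j)(\cdot,z) = \sum_{i \geq 0} e^{-ti} I_i\big((T_{n+1}f_{j,i})(z)\big)$$
is bounded by $1$ in Hilbert--Schmidt norm. Its part $F_j'$ of degree at most $D$ satisfies $\|F_j'\|_{\rL^2} \leq 1$ and $\|F_j - F_j'\|_{\rL^2} \leq e^{-tD}$. By the Cauchy--Schwarz inequality and the boundedness of $F_3$,
$$\Big|\int_{Y_{n+1}} \Tr(F_1F_2F_3) - \int_{Y_{n+1}} \Tr(F_1'F_2'F_3)\Big| \leq 2e^{-tD}.$$
We apply \eqref{eq-wick} to the second integral and then integrate over $z$. The result is a linear combination, with nonnegative coefficients of sum at most $C_D$, of terms
\begin{equation}\label{eq-term}
\int_{Y_{>n+1}} \Tr\big((T_{n+1}\widetilde f_{1,i_1})(T_{n+1}\widetilde f_{2,i_2})(T_{n+1}\widetilde f_{3,i_3})\big).
\end{equation}

Fix such a term. The maps $\widetilde f_{j,i_j}$ act between the representations $\mathcal K_j = \cH_j \otimes H^{\otimes m_j}$ of $K_n \times K_{n+1}$, where $K_{n+1}$ acts trivially on $\cH_j$. They are bounded by $1$ in Hilbert--Schmidt norm, and
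$$\widetilde f_{j,i_j}(kz) = (k_n,k_{n+1})\, \widetilde f_{j,i_j}(z)\, (k_n,k_{n+1})^{-1}.$$
Since $K_n$ acts trivially on $Y_{>n+1}$, their values are $K_n$-intertwiners, and so are the values of $T_{n+1}\widetilde f_{j,i_j}$.

Let $e$ be the projection of $\mathcal K_1$ onto the $Z_n$-fixed vectors. It commutes with $K_n \times K_{n+1}$. We split \eqref{eq-term} by writing $\widetilde f_{1,i_1} = (1-e)\widetilde f_{1,i_1} + e\widetilde f_{1,i_1}$.
\begin{itemize}
\item The space $(1-e)\mathcal K_1$ is charged for $K_n$. By \eqref{eq-flat}, the first part contributes at most $r_n^{-1/2} \leq \eps_{n+1}$.
\item The diagonal subgroup of $Z_n \times Z_{n+1}$ acts trivially on $H$, so it has no nonzero fixed vector in $\mathcal K_1$. Hence $e\mathcal K_1$ is charged for $K_{n+1}$. By the induction hypothesis, the second part contributes at most $\eps_{n+1}$.
\end{itemize}
Altogether, we obtain the bound $2e^{-t_{n+1}D_n} + 2C_{D_n}\eps_{n+1}$, which is at most $\eps_n$ by \eqref{eq-eps}.
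\end{proof}

\subsection{From cocycles to fields of projections}

For any pmp action, we write $\sigma_g(a) = a \circ g^{-1}$. A {\bf $1$-cocycle} is a family of functions $c(g)$ of modulus one with $c(gh) = c(g)\sigma_g(c(h))$. We use the following standard fact.
\begin{itemize}
\item[$(\ast)$] If $d$ is a $1$-cocycle for an ergodic action and $\sup_g\|d(g)-1\|_2 \leq \eta < 1$, then there is a function $v$ of modulus one such that $d(g)\sigma_g(v) = v$ for all $g$ and $\|v-1\|_2 \leq 2\eta$.
\end{itemize}
Indeed, the element of minimal norm in the closed convex hull of the $d(g)$ solves the equation and lies within $\eta$ of $1$. Its modulus is constant by ergodicity, and we take for $v$ its phase.

\begin{prop}\label{prop-lines}
Let $c : \Lambda \times K \to \cU(\rL^\infty(Y))$ be a continuous $1$-cocycle such that $c(k) \in \rL^\infty(Y_1)$ for every $k \in K$. For $n \geq 1$, consider the representation $\pi_n(k) = c(k)\sigma_k$ of $K$ on $\rL^2(Y_{\leq n})$. Then there are measurable maps $q_n$ from $Y_{>n}$ to the rank one projections on $\rL^2(Y_{\leq n})$ such that:
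\begin{enumerate}[\rm (i)]
\item $q_n(kz) = \pi_n(k)q_n(z)\pi_n(k)^*$ for every $k \in K$ and almost every $z$.
\item $\int \|T_nq_n - q_n\|_{\HS}^2 \to 0$ as $n \to \infty$.
\end{enumerate}
\end{prop}

\begin{proof}
All the $\Lambda$-spaces in this proof are Gaussian actions of mixing representations, so they are ergodic. Let $a$ be a free generator of one factor of $\Lambda$ and $h$ an element of the other factor. Since $a$ and $h$ commute,
\begin{equation}\label{eq-commute}
c(a)\, \overline{\sigma_h(c(a))}\, \sigma_a(c(h)) = c(h).
\end{equation}
Below, $y,y',y''$ are points of $Y_{\leq n}$ and $z,z'$ are points of $Y_{>n}$.

\begin{claim}\label{claim-head}
For every $n \geq 1$, there is a function $w$ of modulus one on $Y_{\leq n}^2 \times Y_{>n}$ such that, for all $g \in \Lambda$,
\begin{align}
c(g)(y,z)\, \overline{c(g)(y',z)}\, \sigma_g(w)(y,y',z) &= w(y,y',z), \label{eq-w1} \\
w(y,y',z)\, w(y',y'',z) &= w(y,y'',z). \label{eq-w2}
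\end{align}
\end{claim}

\begin{proof}
Let $\alpha_\theta$ be the automorphism of $\rL^\infty(Y_{\leq n}^2 \times Y_{>n})$ induced by the rotation of angle $\theta$ in the variables $(y,y')$. It commutes with $\Lambda$. Put $c_\theta(g) = \alpha_\theta(c(g))$, so that $c_\theta(g)(y,y',z) = c(g)(y\cos\theta + y'\sin\theta, z)$.

Fix $h$ in one factor of $\Lambda$. As $a$ runs over the generators of the other factor, the unitaries $c(a)\overline{\sigma_h(c(a))}\sigma_a$ define a representation of $\F_2$ on $\rL^2(Y) \otimes \rL^2(Y_{\leq n})$. It is the tensor product of a representation on $\rL^2(Y)$ with the Koopman representation in the variable $y'$. So it has decay $t_n$ on the orthogonal complement of $\rL^2(Y)$. Applying $\alpha_\theta$ to \eqref{eq-commute}, we see that the generator $a$ moves $c_\theta(h)$ by at most $2\|c_\theta(a)-c(a)\|_2$. If $E$ is the projection onto $\rL^2(Y)$, Lemma \ref{lem-gap} gives
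$$\|(1-E)c_\theta(h)\|_2 \leq 2L(t_n)\max_a\|c_\theta(a)-c(a)\|_2.$$
For $0 \leq \theta \leq \pi/2$, the restriction of $E\alpha_\theta$ to $\rL^2(Y)$ is the positive contraction $(\cos\theta)^{\cN_0+\dots+\cN_n}$. Hence $\langle c_\theta(h),c(h)\rangle \geq \|Ec_\theta(h)\|_2^2$, and therefore
$$\|c_\theta(h)-c(h)\|_2^2 \leq 2\|(1-E)c_\theta(h)\|_2^2.$$
Thus $c_\theta \to c$ as $\theta \to 0^+$, uniformly on each factor of $\Lambda$. By the cocycle identity, the convergence is uniform on $\Lambda$.

By $(\ast)$, the $1$-cocycles $c$ and $c_\theta$ of $\Lambda$ are cohomologous for $\theta = \pi/(2m)$ with $m$ a large integer. Applying $\alpha_\theta$ repeatedly, so are $c$ and $c_{\pi/2}$. This gives a solution $w$ of \eqref{eq-w1}. The quotient of the two sides of \eqref{eq-w2} is $\Lambda$-invariant, hence constant. Dividing $w$ by this constant gives \eqref{eq-w2}.
\end{proof}

Fixing a generic $y''$ in \eqref{eq-w2} shows that $w(y,y',z) = f(y,z)\overline{f(y',z)}$ for a function $f$ of modulus one. So $w(\cdot,\cdot,z)$ is the kernel of a rank one projection $q_n(z)$.

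The solution $w$ is unique. Indeed, the ratio of two solutions is a constant by \eqref{eq-w1}, and this constant equals its square by \eqref{eq-w2}. For the same reason, $w$ is the only solution among the functions of modulus one on $Y_{\leq n}^2 \times \Omega_n$. For $k \in K$, the function $c(k)(y)\overline{c(k)(y')}\sigma_k(w)(y,y',z)$ is again a solution, because $k$ commutes with $\Lambda$. It therefore equals $w$, which proves (i).

\begin{claim}\label{claim-tail}
The $1$-cocycles $d_n(g)(y,z,z') = c(g)(y,z)\overline{c(g)(y,z')}$ on $Y_{\leq n} \times \Omega_n$ satisfy $\eta_n \coloneqq \sup_{g \in \Lambda}\|d_n(g)-1\|_2 \to 0$.
\end{claim}

\begin{proof}
For each of the four generators $a$, choose $c_{n,a} \in \cU(\rL^\infty(Y_{\leq n}))$ such that $\delta_n \coloneqq \max_a\|c(a)-c_{n,a}\|_2 \to 0$. Fix $\lambda > 0$, and let $P$ be the spectral projection of $\sum_{m>n}t_m\cN_m$ for $[\lambda,\infty)$. The chaos of multidegree $(i_m)_{m>n}$ has decay $\sum_m i_mt_m$. So the Koopman representation of each factor of $\Lambda$ has decay $\lambda$ on the range of $P$.

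Fix $h$ in one factor of $\Lambda$. As $a$ runs over the generators of the other factor, the unitaries $c_{n,a}\overline{\sigma_h(c_{n,a})}\sigma_a$ define a representation of $\F_2$ on $\rL^2(Y)$. It is the tensor product of a representation on $\rL^2(Y_{\leq n})$ with the Koopman representation on $\rL^2(Y_{>n})$. By \eqref{eq-commute}, the generators move $c(h)$ by at most $2\delta_n$. Lemma \ref{lem-gap} gives $\|(1 \otimes P)c(h)\|_2 \leq 2L(\lambda)\delta_n$, and hence
$$\|d_n(h)-1\|_2^2 = 2 - 2\langle (1 \otimes T_n)c(h),c(h)\rangle \leq 2\lambda + 8L(\lambda)^2\delta_n^2.$$
Let $n \to \infty$ and then $\lambda \to 0$. The convergence is uniform on each factor of $\Lambda$, and hence on $\Lambda$.
\end{proof}

For large $n$, let $v$ be the function given by $(\ast)$ for $d_n$. Then
$$v(y,z,z')\, \overline{v(y',z,z')}\, w(y,y',z')$$
is a solution of \eqref{eq-w1} and \eqref{eq-w2} on $Y_{\leq n}^2 \times \Omega_n$, so it equals $w(y,y',z)$. Thus
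$$\Big(\int_{\Omega_n}\|q_n(z)-q_n(z')\|_{\HS}^2\Big)^{1/2} \leq 2\|v-1\|_2 \leq 4\eta_n.$$
Taking the conditional expectation given $z$ proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm-nontrivial}}

Suppose that $u : \Lambda \times X \to \T$ is an $\omega$-cocycle. We first construct a $1$-cocycle to which Proposition \ref{prop-lines} applies.

The map $K \times X \to Y : (k,x) \mapsto ks(x)$ preserves the measures and identifies $Y$ with the quotient by $Z$. So the Hilbert space
$$\mathcal L = \{\xi \in \rL^2(K \times X) : \xi(\zeta^{-1}k,x) = \zeta\, \xi(k,x) \text{ for all } \zeta \in Z\}$$
is a module over $\rL^\infty(Y)$. For $l \in K$ and $g \in \Lambda$, put
$$(\pi(l)\xi)(k,x) = \xi(l^{-1}k,x), \qquad (\pi(g)^{-1}\xi)(k,x) = \overline{u(g,x)}\; \xi(k\kappa(g,x)^{-1},gx).$$
When two operators of the second kind are composed, the scalar $\omega$ coming from \eqref{eq-omega} cancels the scalar $\overline\omega$ coming from $\overline u$. Hence $\pi$ is a continuous unitary representation of $\Lambda \times K$. It satisfies $\pi(\gamma)(a\xi) = \sigma_\gamma(a)\pi(\gamma)\xi$ for $a \in \rL^\infty(Y)$, and $\pi(\zeta) = \zeta$ for $\zeta \in Z$.

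Since the compact group $(K_0 \times K_1)/Z$ acts essentially freely on $Y_1$, there is an equivariant Borel map $m : Y_1 \to (K_0 \times K_1)/Z$, defined on an invariant conull set. Let $\widetilde m(x) \in K_0 \times K_1$ be a Borel lift of $m(s(x)_1)$. Choose a Borel function $\varphi : K_0 \times K_1 \to \T$ such that $\varphi(\zeta^{-1}l) = \zeta\varphi(l)$ for $\zeta \in Z$. Put
$$\xi_0(k,x) = \varphi\big((k_0,k_1)\widetilde m(x)\big) \quad \text{and} \quad c(\gamma) = \overline{\xi_0} \cdot \pi(\gamma)\xi_0.$$
Then $\xi_0 \in \mathcal L$, and $c : \Lambda \times K \to \cU(\rL^\infty(Y))$ is a continuous $1$-cocycle with $c(\zeta) = \zeta$ for $\zeta \in Z$. For $l \in K$, the value $c(l)(y)$ depends only on $(l_0,l_1)$ and on $m(y_1)$.

Let $\pi_n$ and $q_n$ be as in Proposition \ref{prop-lines}. The representation $\pi_n$ factors through $K_0 \times \dots \times K_n$, and $\pi_n(\zeta) = \zeta$ for $\zeta \in Z$. The group $K_0 \times \dots \times K_{n-1}$ acts trivially on $Y_{>n}$, so it preserves the range of $q_n(z)$ for almost every $z$. It has no nontrivial character. So this range lies in the space $\cH \subset \rL^2(Y_{\leq n})$ of its fixed vectors. On $\cH$, an element $\zeta 1 \in Z_n$ acts like the corresponding element of $Z$, that is, by the scalar $\zeta$.

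Thus $\cH$ is a charged representation of $K_n$, and $q_n : Y_{>n} \to \HS(\cH,\cH)$ is equivariant. By Proposition \ref{prop-noise},
$$\Big|\int \Tr\big((T_nq_n)^3\big)\Big| \leq \eps_n \leq \frac12 \quad \text{for all } n \geq 1.$$
On the other hand, $\Tr(q_n^3) = 1$, and both $q_n$ and $T_nq_n$ are bounded by $1$ in Hilbert--Schmidt norm. By Proposition \ref{prop-lines}(ii), the integral tends to $1$. This is a contradiction. \qed

\section{Approximate intertwining of completely positive maps}

This section prepares the proof of Theorem \ref{thmB}. We write $\cH \prec \mathcal K$ for weak containment of correspondences. This relation is preserved by conjugation, by relative tensor products and by external tensor products (see \cite{AD95, AP}). Since $R$ is an injective factor, all nonzero $R$-$R$-correspondences are weakly equivalent \cite{Co76}.

A normal completely positive map $T : M \to N$ between type ${\rm II_1}$ factors is {\bf sub-Markov} if $T(1) \leq 1$ and $\tau \circ T \leq \tau$. It extends to a contraction $\rL^2(M) \to \rL^2(N)$. Its correspondence $\cH_T$ is generated by a vector $\xi$ with $\langle x\xi y,\xi\rangle = \tau(T(x)y)$. We have $\cH_{S \circ T} \subset \cH_T \otimes_N \cH_S$. We say that $T$ is {\bf $\delta$-isometric} on a set $F \subset \rL^2(M)$ if $\|Tx\|_2^2 \geq (1-\delta)\|x\|_2^2$ for all $x \in F$.

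We will use the following inequality twice. Let $k \in \rL^1(M)^+$, $0 \leq k_0 \leq 1$ and $e = \max(1,k)^{-1/2}$. Then $eke \leq 1$ and
\begin{equation}\label{eq-cut}
\tau((1-e)^2k) \leq \tau((k-1)_+) \leq \|k-k_0\|_1.
\end{equation}

\subsection{Existence}

\begin{prop}\label{prop-existence}
Let $\cH$ be an $M$-$N$-correspondence with $\rL^2(M) \prec \cH \otimes_N \overline{\cH}$. For every finite set $F \subset \rL^2(M)$ and every $\delta > 0$, there is a sub-Markov map $T : M \to N \ovt R$ that is $\delta$-isometric on $F$ and satisfies $\cH_T \subset \cH \otimes \rL^2(R) \otimes \ell^2$.
\end{prop}

\begin{proof}
Let $B \supset M$ be the commutant of the right action of $N$ on $\cH$, with its canonical trace $\Tr$. Then $\rL^2(B) = \cH \otimes_N \overline{\cH}$. By assumption, there is a net of finite families $(\xi_i)$ in $\rL^2(B)$ such that $\sum_i\langle x\xi_iy,\xi_i\rangle \to \tau(xy)$ for all $x,y \in M$. Put $h = \sum_i\xi_i\xi_i^*$, and define $k \in \rL^1(M)$ by $\tau(kx) = \Tr(hx)$. Then $k \to 1$ weakly. After taking convex combinations, we may assume that $\|k-1\|_1 \to 0$. For $u \in \cU(M)$ we have $\sum_i\|u\xi_iu^*-\xi_i\|_2^2 \to 0$, hence $\|uhu^*-h\|_1 \to 0$.

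By \eqref{eq-cut}, $\|ehe-h\|_1 \to 0$. So we may also assume that $\Tr(hx) \leq \tau(x)$ for $x \in M^+$, while $\Tr(h) \to 1$.

Fix a trace preserving embedding $\rL^\infty(0,\infty) \subset R \ovt \rB(\ell^2)$, and consider the projection
$$q = \big(1_{(t,\infty)}(h)\big)_{t>0} \in B \ovt R \ovt \rB(\ell^2).$$
We have $\Tr(qx) = \Tr(hx)$ for $x \in M$. Connes' joint distribution inequality \cite[Section 1.2]{Co76} and the Powers--St\o rmer inequality give
$$\|uqu^*-q\|_2^2 \leq 2\|uh^{1/2}u^*-h^{1/2}\|_2 \leq 2\|uhu^*-h\|_1^{1/2} \to 0.$$
As $\Tr(q) \leq 1$, there is a right $N \ovt R$-modular partial isometry $V : \rL^2(N \ovt R) \to \cH \otimes \rL^2(R) \otimes \ell^2$ with $VV^* = q$. The map $T(x) = V^*xV$ is sub-Markov, and its correspondence is generated by the vector $V1$. Finally, $\|T(u)\|_2 = \|quq\|_2 \to 1$ for every $u \in \cU(M)$. Hence $T^*T \to 1$ strongly on $\rL^2(M)$ along the net.
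\end{proof}

\subsection{Uniqueness}

\begin{lem}\label{lem-inner}
Let $\Phi : M \to M$ be sub-Markov with $\cH_\Phi \prec \rL^2(M)$. In the weak operator topology on $\rL^2(M)$, the map $\Phi$ is a limit of finite sums $x \mapsto \sum_ib_i^*xb_i$, where $b_i \in M$, $\sum_ib_i^*b_i \leq 1$ and $\sum_ib_ib_i^* \leq 1$.
\end{lem}

\begin{proof}
There is a net of finite families $(a_i)$ in $M$ with $\sum_i\tau(a_i^*xa_iy) \to \tau(\Phi(x)y)$ for all $x,y \in M$. The elements $k = \sum_ia_ia_i^*$ and $l = \sum_ia_i^*a_i$ converge weakly in $\rL^1(M)$ to positive contractions. After taking convex combinations, they converge in norm. Put $b_i = \max(1,k)^{-1/2}a_i\max(1,l)^{-1/2}$. These elements satisfy the two inequalities, and $\sum_i\|b_i-a_i\|_2^2 \to 0$ by \eqref{eq-cut}.
\end{proof}

The next proposition is a version of Haagerup's lemma on $\delta$-related tuples \cite{Ha85}. We prove it with semicircular variables.

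\begin{prop}\label{prop-uniqueness}
For every $\eps > 0$ there is $\delta(\eps) > 0$ with the following property. Let $M = M_0 \ovt R$, and let $\Phi : M \to M$ be a sub-Markov map with $\cH_\Phi \prec \rL^2(M)$ that is $\delta(\eps)$-isometric on a finite set $F$. Then there is $u \in \cU(M)$ such that
$$\|u\Phi(x)u^*-x\|_2 \leq \eps\|x\|_2 \quad \text{for all } x \in F.$$
\end{prop}

\begin{proof}
Choose $0 < \eta < 1/2$ with $6\sqrt\eta < \eps/2$. Let $\mu$ be the semicircle law on $[-2,2]$. Fix an odd real polynomial $P$ with $|P| \leq 1$ on $[-2,2]$ and $\int P^2\, d\mu > 1-\eta$. The number $\delta = \delta(\eps)$ will depend only on $\eta$ and $P$.

We may assume that $F$ consists of unit vectors. For $x \in F$, put $y = \Phi(x)$. Lemma \ref{lem-inner} provides $b_1,\dots,b_m$ such that
\begin{equation}\label{eq-related}
\operatorname{Re}\sum_i\langle xb_i,b_iy\rangle > 1-2\delta \quad \text{for all } x \in F.
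\end{equation}
Replace all the $x,y,b_i$ by their conditional expectations onto $M_1 = M_0 \otimes \M_{2^n}(\C)$, with $n$ large. Then \eqref{eq-related} and the inequalities of Lemma \ref{lem-inner} still hold, $\|x\|_2,\|y\|_2 \leq 1$, and $x$ and $y$ have moved by less than $\eps/4$. Write $M = M_1 \ovt R_1$ with $R_1 \cong R$.

In $M_1 \otimes \M_2(\C)$, with the trace $\tau \otimes \Tr$, consider the self-adjoint elements
$$A_i = b_i \otimes e_{12} + b_i^* \otimes e_{21} \quad (1 \leq i \leq m), \qquad A_0 = \Big(1-\sum_{i \geq 1}A_i^2\Big)^{1/2},$$
and the vectors $\xi = x \otimes e_{11}$ and $\xi' = y \otimes e_{22}$. Note that $A_0$ is diagonal. Let $s_0,\dots,s_m$ be free standard semicircular variables, and put $s = \sum_{i \geq 0}A_i \otimes s_i$. Since $\sum_{i \geq 0}A_i^2 = 1$, each noncrossing pairing contributes $1$ to $(\id \otimes \tau)(s^j)$. So $(\id \otimes \tau)(f(s)) = \int f\, d\mu$ for every polynomial $f$. In particular, $\|s\| = 2$.

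By \eqref{eq-related}, both $\|\xi s-s\xi'\|_2^2$ and $\|\xi's-s\xi\|_2^2$ are at most $4\delta$. As $P$ is odd, a telescoping sum gives $\|\xi P(s)-P(s)\xi'\|_2^2 \leq C\delta$, where $C$ depends only on $P$. Moreover, $\|x\|_2\|y\|_2 > 1-2\delta$. Hence, if $\delta$ is small enough,
$$\operatorname{Re}\langle \xi P(s),P(s)\xi'\rangle \geq (1-2\delta)(1-\eta) - C\delta/2 > 1-2\eta.$$

Let $\widetilde P = \max(-1,\min(1,P))$. There are uniformly bounded tuples of self-adjoint matrices in $R_1$ whose joint moments converge to those of $(s_i)$ \cite{VDN92}. Let $s'$ be obtained from $s$ by substituting such a tuple. We approximate $\widetilde P$ by polynomials, uniformly on an interval containing all the spectra. This shows that, for a suitable tuple, the last inequality holds with $\widetilde P(s')$ in place of $P(s)$. The $(1,2)$ entry of $\widetilde P(s')$ is then a contraction $v \in M$ with $\operatorname{Re}\langle xv,vy\rangle > 1-2\eta$ for all $x \in F$.

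It follows that $\|xv-vy\|_2^2 \leq 4\eta$ and $\|xv\|_2,\|vy\|_2 > 1-2\eta$. Write $v = u|v| = |v^*|u$ with $u$ unitary. Since $(1-|v|)^2 \leq 1-|v|^2$, we have $\|(u-v)y\|_2^2 \leq 4\eta$. Similarly, $\|x(u-v)\|_2^2 \leq 4\eta$. Thus $\|xu-uy\|_2 \leq 6\sqrt\eta < \eps/2$. Returning to the original $x$ and $y$ finishes the proof.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\F_\infty$ be free on generators $a_p,b_p$ indexed by the prime numbers, and put $\Gamma = \F_\infty \times \F_\infty$. Let $\Lambda_p = \langle a_p,b_p\rangle \times \langle a_p,b_p\rangle$, and let $\rho_p : \Gamma \to \Lambda_p$ be the retraction that kills the other generators. Let $\Lambda_p \acts X_p$ and $\omega_p$ be the action and the $2$-cocycle constructed in Subsection \ref{ss-chain} for the prime $p$. Let $\Gamma \acts B = \R^\Gamma$ be the Bernoulli shift with standard Gaussian base. Put
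$$X = B \times \prod_p X_p,$$
where $\Gamma$ acts on $X_p$ through $\rho_p$. This action is free, since $\Gamma \acts B$ is. Each free factor of $\Gamma$ acts on $\prod_pX_p$ through the direct sum of ergodic actions on the $X_p$, and it is mixing on $B$. So it is ergodic on $X$.

For a set $S$ of primes, put
$$\omega_S(g,h,x) = \prod_{p \in S}\omega_p(\rho_p(g),\rho_p(h),x_p) \quad \text{and} \quad M_S = \rL^\infty(X) \rtimes_{\omega_S} \Gamma.$$
The product is finite, because each $g \in \Gamma$ satisfies $\rho_p(g) = e$ for all but finitely many $p$.

$(\rm i)$ This is Proposition \ref{prop-rigidity}(i).

$(\rm ii)$ Let $S \neq \emptyset$. For $p \in S$, let $(\theta^p,v_p)$ be given by Theorem \ref{thm-swindle}. Note that $v_p(e,\cdot) = 1$. On $\bigotimes_{p \in S}R \cong R$, the maps
$$\theta_x = \bigotimes_{p \in S}\theta^p_{x_p} \quad \text{and} \quad v(g,x) = \bigotimes_{p \in S}v_p(\rho_p(g),x_p)$$
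show that $\omega_S$ is $R$-trivial. By Lemma \ref{lem-untwist}, $M_S \ovt R \cong M_\emptyset \ovt R$.

$(\rm iii)$ For a $2$-cocycle $\omega$, let $\mathcal P(\omega)$ be the set of primes $p$ for which there is a finitely generated subgroup $\Sigma < \Gamma$ such that the restriction of $\omega$ has order $p$ in $\rH^2(\Sigma \acts X)$. By Proposition \ref{prop-rigidity}(ii), it suffices to show that $\mathcal P(\omega_S) = S$.

On a finitely generated subgroup, $\omega_S$ takes values in the $m$th roots of unity, where $m$ is a product of finitely many primes from $S$. So $\mathcal P(\omega_S) \subset S$. Conversely, let $p \in S$. The restriction of $\omega_S$ to $\Lambda_p$ is $\omega_p$, and $\Lambda_p$ acts trivially on $X_{p'}$ for $p' \neq p$. If this restriction were a coboundary, then by Fubini's theorem $\omega_p$ would be a coboundary for $\Lambda_p \acts B \times X_p$. But $\Lambda_p \acts B$ is the Gaussian action of a multiple of the regular representation, so this contradicts Theorem \ref{thm-nontrivial}. Since $\omega_p^p = 1$, the order is exactly $p$.
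\end{proof}

\begin{rem}\label{rem-two}
A single chain already gives a counterexample. For the free action of $\Lambda = \F_2 \times \F_2$ on $X = \R^\Lambda \times X_2$, the factors $\rL^\infty(X) \rtimes \Lambda$ and $\rL^\infty(X) \rtimes_{\omega_2} \Lambda$ are not McDuff and not stably isomorphic, and their tensor products with $R$ are isomorphic. Here the uniqueness of the Cartan subalgebra suffices to distinguish them, and \cite{MS06} is not needed.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thmB}]
$(\rm i) \Rightarrow (\rm ii)$ Write $\mathcal M = M \ovt R = N \ovt R'$ with $R' \cong R$, and let $\cH = \rL^2(\mathcal M)$. As $\mathcal M$-$\mathcal M$-correspondences,
$$\cH \otimes_N \overline{\cH} \cong \rL^2(N) \otimes \big(\rL^2(R') \otimes \rL^2(R')\big) \sim \rL^2(N) \otimes \rL^2(R') = \rL^2(\mathcal M).$$
As an $M$-$M$-correspondence, $\rL^2(\mathcal M)$ is a multiple of $\rL^2(M)$. The other weak equivalence follows by symmetry.

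$(\rm ii) \Rightarrow (\rm i)$ For even $n$, put $P_n = M \ovt R$ and $\mathcal K_n = \cH \otimes \rL^2(R)$. For odd $n$, put $P_n = N \ovt R$ and $\mathcal K_n = \overline{\cH} \otimes \rL^2(R)$. Then $\mathcal K_n$ is a $P_n$-$P_{n+1}$-correspondence with conjugate $\mathcal K_{n+1}$, and $\mathcal K_n \otimes_{P_{n+1}} \mathcal K_{n+1} \sim \rL^2(P_n)$. Call a sub-Markov map $T : P_n \to P_{n+1}$ {\em admissible} if $\cH_T \prec \mathcal K_n$. This property is preserved by inner automorphisms. The composition of two admissible maps has a correspondence that is weakly contained in $\rL^2(P_n)$.

There are admissible maps that are $\delta$-isometric on any given finite set, for any $\delta > 0$. To see this, apply Proposition \ref{prop-existence} to $\mathcal K_n$, and identify $P_{n+1} \ovt R$ with $P_{n+1}$ by means of an isomorphism $R \ovt R \cong R$. Then $\mathcal K_n \otimes \rL^2(R) \otimes \ell^2$ becomes the external tensor product of $\cH$ or $\overline{\cH}$ with an $R$-$R$-correspondence, so it is weakly contained in $\mathcal K_n$.

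Choose a decreasing sequence $\delta_n > 0$ with $2\delta_n \leq \delta(2^{-n})$, in the notation of Proposition \ref{prop-uniqueness}. Fix dense sequences in the unit balls of $\rL^2(P_0)$ and $\rL^2(P_1)$. We construct finite subsets $F_n$ of the unit ball of $\rL^2(P_n)$ and admissible maps $S_n : P_n \to P_{n+1}$ such that:
\begin{itemize}
\item $F_n$ contains $F_{n-2}$, $S_{n-1}F_{n-1}$ and the first $n$ terms of the dense sequence.
\item $S_n$ is $\delta_n$-isometric on $F_n$.
\item $\|S_{n+1}S_nx-x\|_2 \leq 2^{-n}$ for $x \in F_n$.
\end{itemize}
Start with $F_{-1} = F_0 = \emptyset$ and any admissible $S_0$. Given $F_n$ and $S_n$, choose $F_{n+1}$ as required, and an admissible map $S'$ that is $\delta_{n+1}$-isometric on $F_{n+1}$. Then $S'S_n$ is $2\delta_n$-isometric on $F_n$. Proposition \ref{prop-uniqueness} gives a unitary $u$ such that $S_{n+1} = \Ad(u) \circ S'$ satisfies the third condition.

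For $x \in F_n$,
$$\|S_{n+2}x-S_nx\|_2 \leq \|x-S_{n+1}S_nx\|_2 + \|S_{n+2}S_{n+1}(S_nx)-S_nx\|_2 \leq 2^{1-n}.$$
So the contractions $S_{2n}$ and $S_{2n+1}$ converge strongly, and their limits are mutually inverse. They restrict to subunital completely positive maps $\Theta : P_0 \to P_1$ and $\Theta^{-1} : P_1 \to P_0$. By the Schwarz inequality,
$$x^*x = \Theta^{-1}(\Theta(x^*x)) \geq \Theta^{-1}(\Theta(x)^*\Theta(x)) \geq x^*x \quad \text{for all } x \in P_0.$$
Hence $\Theta(x^*x) = \Theta(x)^*\Theta(x)$, and $\Theta : M \ovt R \to N \ovt R$ is a $\ast$-isomorphism.
\end{proof}

\end{document}
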